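\documentclass{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rmd}{\mathrm{d}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}

\title[Brascamp--Lieb inequalities with complex Gaussian kernels]{Finiteness and Sharp Decay for Brascamp--Lieb Inequalities with Complex Gaussian Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

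\begin{document}

\begin{abstract}
We determine when a multilinear form with a complex Gaussian kernel is bounded on a product of Lebesgue spaces with exponents in $[1,2]$. The kernel singles out an isotropic subspace of phase space, and boundedness is equivalent to a family of dimension conditions on its subspaces, in which positions carry the weights $1/p_j$ and pure frequencies carry the weights $1/p_j'$. In this range of exponents, the criterion extends the finiteness theorem of Bennett, Carbery, Christ and Tao to oscillatory kernels.

For the same exponents, we find the exact decay rate of the multilinear oscillatory integrals of Christ, Li, Tao and Thiele for every quadratic phase. We also characterise the smooth phases that attain the fastest possible rate, which gives a multilinear version of H\"ormander's $L^p$--$L^{p'}$ theorem. None of the estimates has a logarithmic or $\varepsilon$-loss.
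\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gaussian kernels and the finiteness problem}
Multilinear forms with Gaussian kernels were studied by H.~J.~Brascamp and E.~H.~Lieb in \cite{BL,Lieb}. Let $B_j:\bR^n\to\bR^{n_j}$, $1\le j\le m$, be linear surjections, and write $B=(B_1,\dots,B_m):\bR^n\to\bR^N$, where $N=\sum_jn_j$. Let $A$ and $Q$ be real symmetric $n\times n$ matrices with $A\geq0$ and $\ker(A)\cap\ker(B)=\{0\}$. The integral
\begin{equation}\label{eq:form}
\Lambda(\mathbf f)=\int_{\bR^n}e^{-\pi Ax\cdot x+i\pi Qx\cdot x}\prod_{j=1}^mf_j(B_jx)\,\rmd x,\qquad f_j\in\cS(\bR^{n_j}),
\end{equation}
converges absolutely. The \emph{finiteness problem} asks for which data $(B,A,Q,\mathbf p)$ there is a constant $K<\infty$ such that
\begin{equation}\label{eq:main}
|\Lambda(\mathbf f)|\le K\prod_{j=1}^m\|f_j\|_{p_j}.
\end{equation}
Two special cases have a long history.

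\medskip\noindent
\textbf{Positive kernels.}
For $Q=0$, Lieb \cite{Lieb} showed that it is enough to test \eqref{eq:main} on Gaussians. The finiteness problem was then solved by Barthe \cite{Barthe} for $A=0$ and $n_j=1$, and by Bennett, Carbery, Christ and Tao in general.

\begin{theorem*}[Finiteness for positive kernels \cite{BCCT1,BCCT2}]
Let $Q=0$ and $1\le p_j\le\infty$. Then \eqref{eq:main} holds if and only if
\begin{align}
\dim W&\le\sum_j\frac{\dim B_jW}{p_j}&&\text{for all subspaces }W\subseteq\ker(A),\label{eq:bcct1}\\
\codim W&\ge\sum_j\frac{\codim B_jW}{p_j}&&\text{for all subspaces }W\subseteq\bR^n.\label{eq:bcct2}
\end{align}
\end{theorem*}

\noindent
\textbf{Two functions.}
For $m=2$ and $Q\neq0$, the model case of \eqref{eq:main} is the Hausdorff--Young inequality. Lieb \cite{Lieb} proved that Gaussians compute the $L^p\to L^q$ norm of an operator with a complex Gaussian kernel when $1<p\le q<\infty$. Geometric conditions for boundedness were found by Alphonse and Bernier \cite{AB} for quadratic semigroups, and by Giacchi \cite{Giacchi} for metaplectic operators.

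\medskip
The multilinear theory of \cite{Lieb,BCCT1,BCCT2} requires the kernel to be positive, and the oscillation cannot simply be discarded: the Hausdorff--Young inequality is false without it. To our knowledge, no finiteness criterion has been available for $m\geq3$ and general $Q$. We give one for all exponents $1\le p_j\le2$.

\subsection{Multilinear oscillatory integrals}
The problem has a local counterpart. Suppose that $B$ is injective, and consider
\begin{equation}\label{eq:osc}
I_\lambda(\mathbf f)=\int_{\bR^n}e^{2\pi i\lambda\Phi(x)}\chi(x)\prod_{j=1}^mf_j(B_jx)\,\rmd x,\qquad\lambda\geq1,
\end{equation}
where $\Phi$ is real and smooth and $\chi\in C_c^\infty(\bR^n)$. We denote by $\|I_\lambda\|$ the norm of this form on $\prod_jL^{p_j}(\bR^{n_j})$, and we set
\begin{equation}\label{eq:sigma}
\sigma=\frac12\Big(n-\sum_{j=1}^m\frac{n_j}{p_j}\Big).
\end{equation}
For two functions of independent variables in $\bR^d$, H\"ormander's theorem \cite{Hormander} gives $\|I_\lambda\|\lesssim\lambda^{-\sigma}=\lambda^{-d/p'}$ when $p_1=p_2=p\le2$ and the mixed Hessian of $\Phi$ is invertible.

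The general forms \eqref{eq:osc} were investigated by Christ, Li, Tao and Thiele \cite{CLTT}. They proved that $\|I_\lambda\|\lesssim\lambda^{-\varepsilon}$ for some $\varepsilon>0$, for non-degenerate polynomial phases and several classes of maps $B_j$. One such class consists of $m<2n$ linear forms in general position, with $L^2$ norms. Decay for other exponents $p_j$ follows by interpolation \cite[Section 3]{BCCT2}. These arguments do not identify the rate, even for a quadratic phase. Explicit rates are known in particular configurations: we mention the work of Phong, Stein and Sturm \cite{PSS} on independent scalar variables, and the stable $L^2$ estimates of Gressman and Urheim \cite{GU} for an even number of functions on a hypersurface.

\subsection{Present contributions}
For arbitrary maps $B_j$ and exponents $1\le p_j\le 2$, we obtain:
\begin{itemize}
\item a necessary and sufficient condition for \eqref{eq:main},
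\item the exact order of $\|I_\lambda\|$ for every quadratic phase,
\item a characterisation of the smooth phases for which $\|I_\lambda\|\lesssim\lambda^{-\sigma}$ locally.
\end{itemize}
The assumption $1\le p_j\le2$ is in force from now on.

\medskip\noindent
\textbf{The finiteness theorem.}
We write points of the phase space $\bR^{2N}$ either as $z=(u,\xi)$ or as $z=(z_1,\dots,z_m)$, where $z_j=(u_j,\xi_j)\in\bR^{n_j}\times\bR^{n_j}$. Suppose that each $f_j$ is a wave packet with position $u_j$ and frequency $\xi_j$. Then $\Lambda(\mathbf f)$ is small unless $z$ is close to the subspace
\begin{equation}\label{eq:L}
\cL=\big\{(Bx,\xi):\ x\in\ker(A),\ Qx+B^\top\xi=0\big\}\subseteq\bR^{2N}.
\end{equation}
For a subspace $V\subseteq\cL$, let $V_j\subseteq\bR^{2n_j}$ be its image under $z\mapsto z_j$. We split $\dim V_j=a_j(V)+b_j(V)$ into positions and pure frequencies:
\[
a_j(V)=\dim\{u_j:(u_j,\xi_j)\in V_j\},\qquad b_j(V)=\dim\{\xi_j:(0,\xi_j)\in V_j\}.
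\]

\begin{definition}[Admissible datum]\label{def:adm}
The \emph{excess} of a subspace $V\subseteq\cL$ is
\[
\delta(V)=\dim V-\sum_{j=1}^m\Big(\frac{a_j(V)}{p_j}+\frac{b_j(V)}{p_j'}\Big).
\]
We put $\gamma=\max_{V\subseteq\cL}\delta(V)\geq0$, and we call $(B,A,Q,\mathbf p)$ \emph{admissible} if $\gamma=0$.
\end{definition}

\begin{theorem}[Finiteness for complex Gaussian kernels]\label{thm:main}
The following are equivalent.
\begin{enumerate}[(i)]
\item Inequality \eqref{eq:main} holds, with some $K<\infty$, for all Schwartz functions.
\item Inequality \eqref{eq:main} holds, with some $K<\infty$, for all centred complex Gaussians.
\item $\delta(V)\le0$ for every subspace $V\subseteq\cL$ such that each $V_j$ is isotropic.
\item The datum $(B,A,Q,\mathbf p)$ is admissible.
\end{enumerate}
\end{theorem}

The integers $\dim V$, $a_j(V)$ and $b_j(V)$ take finitely many values. Hence the admissible points $(1/p_j)_j$ form a closed convex polytope in $[1/2,1]^m$, which depends on the kernel only through $\cL$.

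\begin{example}
For $\iint e^{2\pi ix_1x_2}f_1(x_1)f_2(x_2)\,\rmd x_1\rmd x_2$, the space $\cL$ consists of the points with $z_1=(x_1,-x_2)$ and $z_2=(x_2,-x_1)$. The lines $x_2=0$ and $x_1=0$ give $1\le1/p_1+1/p_2'$ and $1\le 1/p_1'+1/p_2$. This is the Hausdorff--Young relation $p_1=p_2$.

For $Q=0$, the subspaces $BW\times\{0\}$ with $W\subseteq\ker(A)$ give \eqref{eq:bcct1}. The subspaces $\{0\}\times\big(\ker(B^\top)\cap\bigoplus_j(B_jW)^\perp\big)$ have dimension at least $\sum_j\codim B_jW-\codim W$, and they give \eqref{eq:bcct2}. The two classical conditions thus come from subspaces of pure positions and of pure frequencies. When $Q\neq0$, subspaces that mix the two are also needed.
\end{example}

\noindent
\textbf{The exact decay rate for quadratic phases.}
The number $\gamma$ also has a quantitative meaning. In the next two theorems $A=0$, the map $B$ is injective, and $\cN=\ker(B^\top)$. Note that $\{0\}\times\cN\subseteq\cL$ for every $Q$.

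\begin{theorem}[Sharp decay]\label{thm:decay}
Let $\Phi(x)=\frac12Qx\cdot x$ and $\chi\not\equiv0$. If $\delta(V)>0$ for some subspace $V\subseteq\{0\}\times\cN$, then $\|I_\lambda\|=\infty$ for all $\lambda\geq1$. Otherwise,
\[
\|I_\lambda\|\approx\lambda^{-\sigma+\gamma/2},\qquad\lambda\geq1.
\]
\end{theorem}

\noindent
\textbf{A multilinear H\"ormander theorem.}
For a smooth phase, the Hessian alone decides whether the rate $\lambda^{-\sigma}$ is attained.

\begin{theorem}[Smooth phases]\label{thm:smooth}
Let $x_0\in\bR^n$ and $Q=\nabla^2\Phi(x_0)$.
\begin{enumerate}[(i)]
\item If $(B,0,Q,\mathbf p)$ is admissible, then $x_0$ has a neighbourhood $U$ such that $\|I_\lambda\|\lesssim\lambda^{-\sigma}$ for every $\chi\in C_c^\infty(U)$.
\item If $\chi(x_0)\neq0$ and $\|I_\lambda\|\lesssim\lambda^{-\sigma}$, then $(B,0,Q,\mathbf p)$ is admissible. The bound $\|I_\lambda\|=o(\lambda^{-\sigma})$ never holds when $\chi(x_0)\neq0$.
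\end{enumerate}
\end{theorem}

\begin{example}
Let $\Phi$ be smooth on $\bR^5$ with $\Phi(x)=x_1x_2+x_2x_3+x_3x_4+x_4x_5+x_5x_1+O(|x|^3)$. By Theorem~\ref{thm:smooth} and Proposition~\ref{prop:cycle}, for $1\le p\le2$ and $\chi$ supported near the origin,
\[
\Big|\int_{\bR^5}e^{2\pi i\lambda\Phi(x)}\chi(x)\prod_{j=1}^5f_j(x_j)\,\rmd x\Big|\lesssim\lambda^{-\frac5{2p'}}\prod_{j=1}^5\|f_j\|_p .
\]
For $p=2$ the rate is $\lambda^{-5/4}$. If the variables are split into two groups, the mixed Hessian has rank at most two, so H\"ormander's theorem gives only $\lambda^{-1}$.
\end{example}

\begin{remark}
We do not compute the best constant in \eqref{eq:main}, and we do not settle the case in which some $p_j>2$. Our argument uses the Hausdorff--Young inequality and the fact that $1/p_j-1/p_j'\geq0$, and both fail in that case.
\end{remark}

\noindent
\textbf{The method.}
We expand each $f_j$ in wave packets and apply the Hausdorff--Young inequality in the frequency variable, with the position frozen. The resulting mixed norm splits into two ordinary norms. This bounds $\Lambda$ by a \emph{positive} Brascamp--Lieb form on $\cL$ in $2m$ functions. To see that nothing is lost, we show that the excess is maximised by a subspace with isotropic projections, and that every such subspace is detected by Gaussians.

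Wave packet expansions of multilinear oscillatory integrals appear in \cite{GU,Christ}. The reduction to isotropic projections is analogous to the comparison between semistability of an orthogonal bundle and of its underlying vector bundle \cite{Ramanan}. For positive forms, the largest excess was identified as a growth exponent by Maldague \cite{Maldague}.

\medskip\noindent
\textbf{Outline.}
Section~\ref{sec:prelim} states the positive inequalities that we use and contains the lemmas on wave packets and isotropic subspaces. Theorem~\ref{thm:main} is proved in Section~\ref{sec:finite}, and Theorems~\ref{thm:decay} and~\ref{thm:smooth} in Section~\ref{sec:osc}. In Section~\ref{sec:appl} we make the criterion explicit in three situations. Appendix~\ref{app} proves a truncated Brascamp--Lieb inequality.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Implicit constants may depend on the datum, on $\Phi$ and on $\chi$. They never depend on the functions $f_j$ or on the parameters $R,\lambda\geq1$. The orthogonal projection onto a subspace $E$ is $P_E$. A \emph{step function} on $\bR^d$ is a function that is constant on each cube $k+[0,1)^d$, $k\in\mathbb Z^d$. Norms with exponent $\infty$ are understood as suprema. We write $\|F\|_{\ell^r(L^\infty)}$ for the $\ell^r$ norm of the suprema of $|F|$ over the cubes of a unit lattice.

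For $1\le p\le2$, define $s\in[1,\infty]$ by $1/s=1/p-1/p'$, and let $s_j$ correspond to $p_j$. Then $1/s_j+2/p_j'=1$, and
\begin{equation}\label{eq:excess}
\delta(V)=\dim V-\sum_{j=1}^m\Big(\frac{a_j(V)}{s_j}+\frac{\dim V_j}{p_j'}\Big).
\end{equation}

\subsection{Positive Brascamp--Lieb inequalities}\label{sub:BL}
Let $H$ be a Euclidean space, let $\ell_0,\ell_1,\dots,\ell_k$ be linear maps from $H$ to Euclidean spaces, and let $r_1,\dots,r_k\in[1,\infty]$. For a subspace $W\subseteq H$, put
\[
\Delta(W)=\dim W-\sum_{i=1}^k\frac{\dim\ell_iW}{r_i}.
\]
By \eqref{eq:excess}, the excess $\delta$ is the function $\Delta$ associated with $H=\cL$ and the $2m$ maps
\begin{equation}\label{eq:maps}
z\mapsto u_j\quad\text{with exponent }s_j,\qquad z\mapsto z_j\quad\text{with exponent }p_j'.
\end{equation}

\begin{theorem}[{\cite[Theorems 2.3 and 2.5]{BCCT2}}]\label{thm:BCCT}
Let $F_i$ be non-negative measurable functions on $\ell_iH$.
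\begin{enumerate}[(i)]
\item If $\Delta(W)\le0$ for all $W\subseteq\ker(\ell_0)$, and $\Delta(W)\le\Delta(H)$ for all $W\subseteq H$, then
\[
\int_{\{|\ell_0v|\le1\}}\prod_{i=1}^kF_i(\ell_iv)\,\rmd v\lesssim\prod_{i=1}^k\|F_i\|_{r_i}.
\]
\item If $\Delta(W)\le0$ for all $W\subseteq H$, then
\[
\int_H\prod_{i=1}^kF_i(\ell_iv)\,\rmd v\lesssim\prod_{i=1}^k\|F_i\|_{\ell^{r_i}(L^\infty)}.
\]
\end{enumerate}
\end{theorem}

A factor with $\ell_i=0$ is a constant, and its norm is its value. The next statement is the nonlinear inequality of Bennett, Bez, Buschenhenke, Cowling and Flock \cite[Theorem 1.1]{BBBCF}, combined with the finiteness criterion \cite[Theorem 2.1]{BCCT2}.

\begin{theorem}\label{thm:NBL}
Assume that $\Delta(H)=0$ and $\Delta(W)\le0$ for all $W\subseteq H$. Let $\psi_i$ be $C^2$ submersions near $v_0\in H$ with $\rmd\psi_i(v_0)=\ell_i$. Then $v_0$ has a neighbourhood $O$ such that
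\[
\int_O\prod_{i=1}^kF_i(\psi_i(v))\,\rmd v\lesssim\prod_{i=1}^k\|F_i\|_{r_i}
\]
for all non-negative Borel functions $F_i$.
\end{theorem}

Finally, we need a variant of the growth estimate of \cite{Maldague} in which only some variables are truncated.

\begin{lemma}\label{lem:trunc}
Let $\ell_i:H\to\bR^{d_i}$, and assume that $\Delta(W)\le0$ for all $W\subseteq\ker(\ell_0)$. Then
\[
\int_{\{|\ell_0v|\le R\}}\prod_{i=1}^kF_i(\ell_iv+w_i)\,\rmd v\lesssim R^{\max_W\Delta(W)}\prod_{i=1}^k\|F_i\|_{L^{r_i}(\bR^{d_i})},
\]
uniformly in $R\geq1$, in $w_i\in\bR^{d_i}$ and in the non-negative step functions $F_i$.
\end{lemma}
\begin{proof}
This is proved in Appendix~\ref{app}.
\end{proof}

\subsection{The short-time Fourier transform}
Let $\varphi(y)=2^{d/4}e^{-\pi|y|^2}$ on $\bR^d$. For $z=(u,\xi)$, put $\varphi_z(y)=e^{2\pi i\xi\cdot y}\varphi(y-u)$ and $\cV f(z)=\langle f,\varphi_z\rangle$. If $f\in\cS(\bR^d)$, then $\cV f\in\cS(\bR^{2d})$ and
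\begin{equation}\label{eq:inversion}
f=\int_{\bR^{2d}}\cV f(z)\varphi_z\,\rmd z.
\end{equation}
The same holds with any $L^2$-normalised Schwartz function in place of $\varphi$, see \cite{Grochenig}. For a function $F$ on $\bR^d\times\bR^d$ we use the mixed norm
\[
\|F\|_{[p]}=\Big(\int_{\bR^d}\|F(u,\cdot)\|_{p'}^p\,\rmd u\Big)^{1/p}.
\]
Part (i) of the next lemma is a standard embedding into a Wiener amalgam space.

\begin{lemma}\label{lem:mixed}
Let $1\le p\le2$.
\begin{enumerate}[(i)]
\item $\|\cV f\|_{[p]}\le\|\varphi\|_p\|f\|_p$ for every $f\in\cS(\bR^d)$.
\item Let $F\geq0$ be either a step function with $\|F\|_{[p]}<\infty$ or the modulus of a Schwartz function. Then $F(u,\xi)=G(u)H(u,\xi)$ at every point, where $G,H\geq0$ and $\|G\|_s\|H\|_{p'}\le\|F\|_{[p]}$. If $F$ is a step function, then so are $G$ and $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\cV f(u,\cdot)$ is the Fourier transform of $f\varphi(\cdot-u)$. By the Hausdorff--Young inequality, $\|\cV f(u,\cdot)\|_{p'}^p\le\int|f(y)|^p\varphi(y-u)^p\rmd y$. Integration in $u$ gives (i).

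For (ii), let $\nu(u)=\|F(u,\cdot)\|_{p'}$. Where $\nu(u)=0$, the function $F(u,\cdot)$ vanishes identically, and we set $G=H=0$. Elsewhere we set $G=\nu^{2-p}$ and $H=\nu^{p-2}F$. Since $2-p=p/s$ and $p-1=p/p'$, we get $\|G\|_s\le\|\nu\|_p^{2-p}$ and $\|H\|_{p'}\le\|\nu\|_p^{p-1}$. This includes the endpoints, as $H\le1$ for $p=1$ and $G\le1$ for $p=2$.
\end{proof}

\subsection{Isotropic subspaces}
Each phase space carries the symplectic form $\omega((u,\xi),(u',\xi'))=\xi\cdot u'-\xi'\cdot u$, and the form on $\bR^{2N}$ is the sum of those on the factors $\bR^{2n_j}$. A subspace is \emph{isotropic} if $\omega$ vanishes on it. In a symplectic space, such a subspace has at most half the dimension. The space $\cL$ is isotropic, because on it
\[
\omega\big((Bx,\xi),(Bx',\xi')\big)=B^\top\xi\cdot x'-B^\top\xi'\cdot x=-Qx\cdot x'+Qx'\cdot x=0.
\]

\begin{lemma}\label{lem:iso}
Every subspace $V\subseteq\cL$ contains a subspace $V'$ such that each $V_j'$ is isotropic and $\delta(V')\geq\delta(V)$.
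\end{lemma}
\begin{proof}
Let $E_j$ be the kernel of the restriction of $\omega$ to $V_j$. Then $E_j$ is isotropic and $V_j/E_j$ is symplectic, say of dimension $2k_j$. Put $V'=V\cap\bigoplus_jE_j$. Each $V_j'$ lies in $E_j$ and is therefore isotropic. The image of $V$ in the symplectic space $\bigoplus_jV_j/E_j$ is isotropic, so
\begin{equation}\label{eq:iso1}
\dim V-\dim V'\le\sum_jk_j.
\end{equation}
Let $Y_j=\{0\}\times\bR^{n_j}$. The image of $V_j\cap Y_j$ in $V_j/E_j$ is isotropic as well, which gives $\dim(V_j\cap Y_j)-\dim(E_j\cap Y_j)\le k_j$. The projection of $E_j$ to the position variables thus has dimension
\[
\dim E_j-\dim(E_j\cap Y_j)\le(\dim V_j-2k_j)-(b_j(V)-k_j)=a_j(V)-k_j.
\]
Consequently $a_j(V')\le a_j(V)-k_j$ and $\dim V_j'\le\dim V_j-2k_j$. By \eqref{eq:excess} and \eqref{eq:iso1},
\[
\delta(V')-\delta(V)\geq\sum_jk_j\Big(-1+\frac1{s_j}+\frac2{p_j'}\Big)=0.\qedhere
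\]
\end{proof}

\section{The finiteness theorem}\label{sec:finite}
For $R\geq1$, let $\Lambda_R$ be the form \eqref{eq:form} with $A$ replaced by $A+R^{-2}I$. The objects $\cL$, $\delta$ and $\gamma$ still refer to the original matrix $A$. We bound $\Lambda_R$ from below and from above, as both bounds will be needed again for Theorem~\ref{thm:decay}.

\subsection{Necessity}

\begin{proposition}\label{prop:lower}
Let $V\subseteq\cL$ be a subspace such that each $V_j$ is isotropic. For every $R\geq1$ there are centred complex Gaussians $f_{j,R}$ with
\[
\min\big\{|\Lambda(\mathbf f_R)|,|\Lambda_R(\mathbf f_R)|\big\}\gtrsim R^{\delta(V)}\prod_j\|f_{j,R}\|_{p_j}.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1 (the test functions).}
Let $U_j=\{u:(u,\xi)\in V_j\}$ and $Z_j=\{\zeta:(0,\zeta)\in V_j\}$, of dimensions $a_j$ and $b_j$. Choose a linear map $D_j$ of $\bR^{n_j}$ that vanishes on $U_j^\perp$ and satisfies $(u,D_ju)\in V_j$ for $u\in U_j$. Since $V_j$ is isotropic, $U_j\perp Z_j$ and the matrix $P_{U_j}D_j$ is symmetric. Hence $S_j=D_j+D_j^\top-P_{U_j}D_j$ is symmetric and agrees with $D_j$ on $U_j$, so that
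\begin{equation}\label{eq:Vj}
V_j=\{(u,S_ju+\zeta):u\in U_j,\ \zeta\in Z_j\}.
\end{equation}
Let $\Pi_j=I-P_{U_j}-P_{Z_j}$, and define
\[
f_{j,R}(y)=\exp\big(-\pi(R^{-2}P_{U_j}+\Pi_j+R^2P_{Z_j}-iS_j)y\cdot y\big).
\]
Then $\|f_{j,R}\|_{p_j}\approx R^{(a_j-b_j)/p_j}$.

\medskip\noindent
\textbf{Step 2 (a determinant).}
Let $Z=\bigoplus_jZ_j$ and $b=\dim Z$, and define $C:\bR^n\to Z$ by $Cx=(P_{Z_j}B_jx)_j$. Both $|\Lambda(\mathbf f_R)|$ and $|\Lambda_R(\mathbf f_R)|$ have the form $|\det T_R|^{-1/2}$, where
\[
T_R=T+R^{-2}T'+R^2C^\top C,\qquad T=A-iQ+\sum_jB_j^\top(\Pi_j-iS_j)B_j.
\]
Here $T'=\sum_jB_j^\top P_{U_j}B_j$ for $\Lambda$, and the identity is added to $T'$ for $\Lambda_R$. By the Schur complement formula on the complexification of $\bR^n\oplus Z$,
\begin{equation}\label{eq:schur}
\det T_R=R^{2b}\det\left[J+R^{-2}\begin{pmatrix}T'&0\\0&I\end{pmatrix}\right],\qquad J=\begin{pmatrix}T&iC^\top\\iC&0\end{pmatrix}.
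\end{equation}

\medskip\noindent
\textbf{Step 3 (the kernel of $J$).}
Take $(Bx,\xi)\in V$ with $x\in\ker(A)$. The vector $x$ is unique, since $B$ is injective on $\ker(A)$. By \eqref{eq:Vj}, we have $B_jx\in U_j$ and $\xi_j=S_jB_jx+\zeta_j$ with $\zeta\in Z$. In particular $Cx=0$ and $\Pi_jB_jx=0$. Using $Qx+B^\top\xi=0$, we obtain
\[
Tx=-iQx-i\sum_jB_j^\top(\xi_j-\zeta_j)=iC^\top\zeta.
\]
Thus $(Bx,\xi)\mapsto(x,-\zeta)$ is an injective linear map from $V$ to the real vectors in $\ker(J)$. So $J$ has corank at least $\dim V$, and the determinant on the right of \eqref{eq:schur} is $O(R^{-2\dim V})$. It follows that $|\det T_R|^{-1/2}\gtrsim R^{\dim V-b}$. This is the claim, because
\[
\dim V-b-\sum_j\frac{a_j-b_j}{p_j}=\delta(V).\qedhere
\]
\end{proof}

\subsection{Sufficiency}

\begin{proposition}\label{prop:upper}
Assume that $\delta(V)\le0$ for every subspace $V\subseteq\{0\}\times\ker(B^\top)$. Then
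\[
|\Lambda_R(\mathbf f)|\lesssim R^\gamma\prod_j\|f_j\|_{p_j},\qquad R\geq1.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1 (the form on wave packets).}
Let $k_R(z)=\Lambda_R(\varphi_{z_1},\dots,\varphi_{z_m})$. We claim that there is $c>0$, independent of $R$, such that
\begin{equation}\label{eq:kernel}
|k_R(z)|\lesssim e^{-c\rho(z)},\qquad\rho(z)=\dist(z,\cL)^2+R^{-2}|u|^2.
\end{equation}
The matrix $M=A+R^{-2}I+B^\top B$ lies between two fixed positive definite matrices. With $x_*=M^{-1}B^\top u$, completing the square gives
\[
Ax\cdot x+R^{-2}|x|^2+|Bx-u|^2=M(x-x_*)\cdot(x-x_*)+h,
\]
where $h=Ax_*\cdot x_*+R^{-2}|x_*|^2+|Bx_*-u|^2$. Put $\tau=Qx_*+B^\top\xi$. We translate by $x_*$ and evaluate the Gaussian integral:
\[
|k_R(z)|=2^{N/4}|\det(M-iQ)|^{-1/2}\exp\big(-\pi h-\pi\operatorname{Re}[(M-iQ)^{-1}]\tau\cdot\tau\big).
\]
The determinant is bounded below, and $\operatorname{Re}[(M-iQ)^{-1}]=(M+QM^{-1}Q)^{-1}$ is uniformly positive definite. It remains to check that $\rho(z)\lesssim h+|\tau|^2$.

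The kernel of the linear map $(x,u,\xi)\mapsto(Ax,\,Bx-u,\,Qx+B^\top\xi)$ projects onto $\cL$. The distance from $(x_*,u,\xi)$ to this kernel is controlled by the norm of its image, so $\dist(z,\cL)^2\lesssim h+|\tau|^2$. Moreover $|u|\le|Bx_*|+|Bx_*-u|\lesssim Rh^{1/2}$. This proves \eqref{eq:kernel}.

\medskip\noindent
\textbf{Step 2 (reduction to a positive form).}
By \eqref{eq:inversion} and Fubini's theorem,
\[
|\Lambda_R(\mathbf f)|\lesssim\int_{\bR^{2N}}e^{-c\rho(z)}\prod_j|\cV f_j(z_j)|\,\rmd z.
\]
Let $F_j$ be the step function whose value on each unit cube is the mean of $|\cV f_j|$ there. It is dominated by the convolution of $|\cV f_j|$ with the indicator of $[-1,1]^{2n_j}$. By Minkowski's inequality and Lemma~\ref{lem:mixed}, we can write $F_j(z_j)=G_j(u_j)H_j(z_j)$ with step functions satisfying
\begin{equation}\label{eq:GH}
\|G_j\|_{s_j}\|H_j\|_{p_j'}\lesssim\|f_j\|_{p_j}.
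\end{equation}
If $z$ and $z'$ lie in the same unit cube, then $\rho(z')\le2\rho(z)+O(1)$. We may therefore replace $|\cV f_j|$ by $F_j$ at the cost of halving $c$. Next write $z=v+w$ with $v\in\cL$ and $w\in\cL^\perp$, and let $u(v)$ be the position component of $v$. Since $R\geq1$, we have $|w|^2+R^{-2}|u(v)|^2\lesssim\rho(z)$. Hence, for some $c'>0$,
\begin{equation}\label{eq:positive}
|\Lambda_R(\mathbf f)|\lesssim\sup_{w\in\cL^\perp}\int_\cL e^{-c'|u(v)|^2/R^2}\prod_jG_j\big(u_j(v+w)\big)H_j(v_j+w_j)\,\rmd v.
\end{equation}

\medskip\noindent
\textbf{Step 3 (the positive form).}
Apply Lemma~\ref{lem:trunc} on $\cL$ with the maps \eqref{eq:maps} and with $\ell_0v=u(v)$. Then $\Delta=\delta$ and $\ker(\ell_0)=\{0\}\times\ker(B^\top)$, so its hypothesis holds. Splitting \eqref{eq:positive} into the regions $|u(v)|\le R$ and $2^{l-1}R<|u(v)|\le2^lR$, $l\geq1$, and using \eqref{eq:GH}, we find
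\[
|\Lambda_R(\mathbf f)|\lesssim\Big(R^\gamma+\sum_{l\geq1}e^{-c'4^{l-1}}(2^lR)^\gamma\Big)\prod_j\|f_j\|_{p_j}\lesssim R^\gamma\prod_j\|f_j\|_{p_j}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Clearly (i) implies (ii). Proposition~\ref{prop:lower}, with $R\to\infty$, shows that (ii) implies (iii). Lemma~\ref{lem:iso} shows that (iii) implies (iv). If (iv) holds, then Proposition~\ref{prop:upper} bounds $\Lambda_R$ uniformly in $R$. For Schwartz functions $\Lambda_R(\mathbf f)\to\Lambda(\mathbf f)$ by dominated convergence, and (i) follows.\qed

\section{Decay of multilinear oscillatory integrals}\label{sec:osc}
In this section $A=0$ and $B$ is injective. Every linear form on $\bR^n$ can then be written as $\sum_j\eta_j\cdot B_jx$. Hence an affine term in the phase can be absorbed into the functions $f_j$ without changing their norms.

Put $R=\lambda^{1/2}$, $\Phi_R(y)=R^2\Phi(y/R)$ and
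\[
J_R(\mathbf g)=\int_{\bR^n}e^{2\pi i\Phi_R(y)}\chi(y/R)\prod_jg_j(B_jy)\,\rmd y.
\]
If $g_j=f_j(\cdot/R)$, then $I_\lambda(\mathbf f)=R^{-n}J_R(\mathbf g)$ and $\|g_j\|_{p_j}=R^{n_j/p_j}\|f_j\|_{p_j}$. By \eqref{eq:sigma},
\begin{equation}\label{eq:scaling}
\|I_\lambda\|=\lambda^{-\sigma}\|J_R\|.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:decay}}
We allow any Schwartz function as a cutoff. A modulation of $\chi$ does not change $\|I_\lambda\|$. Neither does a translation, because translating a quadratic phase changes it by an affine function. By \eqref{eq:inversion} with general windows, each of $\chi$ and $e^{-\pi|\cdot|^2}$ is a superposition of modulated translates of the other, with an integrable density that is independent of $\lambda$. The two cutoffs therefore give comparable norms, and we may take $\chi(x)=e^{-\pi|x|^2}$. Then $J_R=\Lambda_R$.

The form $\Lambda_R$ has the datum $(B,R^{-2}I,Q,\mathbf p)$, whose space \eqref{eq:L} is $\{0\}\times\cN$. If this space contains a subspace of positive excess, then $\Lambda_R$ is unbounded by Theorem~\ref{thm:main}. Otherwise $\|\Lambda_R\|\lesssim R^\gamma$ by Proposition~\ref{prop:upper}. By Lemma~\ref{lem:iso}, the maximum $\gamma$ is attained at a subspace with isotropic projections, so Proposition~\ref{prop:lower} gives $\|\Lambda_R\|\gtrsim R^\gamma$. The theorem follows from \eqref{eq:scaling}.\qed

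\subsection{Proof of Theorem~\ref{thm:smooth}}
After a translation and the removal of an affine term, we may assume that $x_0=0$, $\Phi(0)=0$ and $\nabla\Phi(0)=0$.

\medskip\noindent
\textbf{Step 1 (necessity).}
As $R\to\infty$, we have $\Phi_R(y)\to\frac12Qy\cdot y$. By dominated convergence, $J_R(\mathbf g)\to\chi(0)\Lambda(\mathbf g)$ for Schwartz functions $g_j$. Suppose that $\chi(0)\neq0$. If $\|J_R\|$ is bounded, then $\Lambda$ is bounded, and the datum is admissible by Theorem~\ref{thm:main}. Also $\|J_R\|$ cannot tend to zero, since $\Lambda$ does not vanish on Gaussians. In view of \eqref{eq:scaling}, this proves (ii).

\medskip\noindent
\textbf{Step 2 (a positive inequality).}
Assume from now on that the datum is admissible. On the $N$-dimensional space $\bR^n\times\cN$, define
\[
\Gamma(x,\eta)=\big(Bx,\ \eta-B(B^\top B)^{-1}\nabla\Phi(x)\big)\in\bR^{2N},
\]
with components $\Gamma_j(x,\eta)\in\bR^{2n_j}$. We claim that $0$ has a bounded neighbourhood $U$ such that
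\begin{equation}\label{eq:curved}
\int_U\int_\cN\prod_jF_j(\Gamma_j(x,\eta))\,\rmd\eta\,\rmd x\lesssim\prod_j\|F_j\|_{[p_j]}
\end{equation}
whenever the $F_j$ are moduli of Schwartz functions.

The differential $\rmd\Gamma(0,0)$ is an isomorphism onto $\cL$. Thus $\dim\cL=N$ and $a_j(\cL)=n_j$. The condition $\delta(\cL)\le0$ gives
\[
N\le\sum_j\Big(\frac{n_j}{s_j}+\frac{\dim\cL_j}{p_j'}\Big)\le\sum_j\Big(\frac{n_j}{s_j}+\frac{2n_j}{p_j'}\Big)=N.
\]
So $\delta(\cL)=0$, and $\Gamma_j$ is a submersion near $(0,0)$ whenever $p_j'<\infty$.

Factor $F_j=G_jH_j$ as in Lemma~\ref{lem:mixed}. We bound the factors with infinite exponent by their suprema, and we apply Theorem~\ref{thm:NBL} to the remaining maps $(x,\eta)\mapsto B_jx$ and $\Gamma_j$. This provides a bounded neighbourhood $U\times U'$ of $(0,0)$. Now $\Gamma(x,\eta+\eta')=\Gamma(x,\eta')+(0,\eta)$, and $|\Gamma|\le r_0$ on $U\times U'$ for some $r_0$. Applying the inequality to translates of the $H_j$, we get for every $\eta\in\cN$
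\[
\int_U\int_{U'}\prod_jF_j(\Gamma_j(x,\eta+\eta'))\,\rmd\eta'\rmd x\lesssim\prod_j\|G_j\|_{s_j}h_j(\eta_j),
\]
where $h_j(t)$ is the $L^{p_j'}$ norm of $H_j$ on $\{(u_j,\xi_j):|\xi_j-t|\le r_0\}$. The restriction of $h_j$ to any subspace has $\ell^{p_j'}(L^\infty)$ norm $\lesssim\|H_j\|_{p_j'}$.

We integrate over $\eta\in\cN$ and apply Theorem~\ref{thm:BCCT}(ii) to the maps $\eta\mapsto\eta_j$ with exponents $p_j'$. Its hypothesis is that $\delta(\{0\}\times W)\le0$ for all $W\subseteq\cN$, which is part of admissibility. This proves \eqref{eq:curved}.

Since $\|F_j(R\,\cdot+w_j)\|_{[p_j]}=R^{-n_j}\|F_j\|_{[p_j]}$ and $\sum_jn_j=N$, inequality \eqref{eq:curved} rescales to
\begin{equation}\label{eq:curvedR}
\int_{RU}\int_\cN\prod_jF_j\big(R\,\Gamma_j(y/R,\eta/R)+w_j\big)\,\rmd\eta\,\rmd y\lesssim\prod_j\|F_j\|_{[p_j]},
\end{equation}
uniformly in $R\geq1$ and $w\in\bR^{2N}$.

\medskip\noindent
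\textbf{Step 3 (sufficiency).}
Let $\chi\in C_c^\infty(U)$. For $z=(u,\xi)$,
\[
J_R(\varphi_{z_1},\dots,\varphi_{z_m})=2^{N/4}\int e^{2\pi i\theta(y)}\chi(y/R)e^{-\pi|By-u|^2}\rmd y,\qquad\theta(y)=\Phi_R(y)+\xi\cdot By.
\]
On $RU$, the derivatives of $\theta$ of order at least two are bounded uniformly in $R$ and $\xi$. The operator $(1+|\nabla\theta|^2)^{-1}\big(1+(2\pi i)^{-1}\nabla\theta\cdot\nabla\big)$ fixes $e^{2\pi i\theta}$, and its coefficients and all their derivatives are $O((1+|\nabla\theta|)^{-1})$. Repeated integration by parts gives
\[
|J_R(\varphi_{z_1},\dots,\varphi_{z_m})|\lesssim\int_{RU}\big(1+|By-u|+|\nabla\Phi_R(y)+B^\top\xi|\big)^{-2N-1}\rmd y.
\]
For fixed $y$, every $z\in\bR^{2N}$ has a unique expression
\[
z=R\,\Gamma(y/R,\eta/R)+w,\qquad\eta\in\cN,\quad w=(w',w'')\in\bR^N\times\cN^\perp,
\]
and $\rmd z=\rmd\eta\,\rmd w$. In these coordinates $u-By=w'$ and $\nabla\Phi_R(y)+B^\top\xi=B^\top w''$, with $|B^\top w''|\approx|w''|$. By \eqref{eq:inversion},
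\[
|J_R(\mathbf g)|\lesssim\int_{\bR^N\times\cN^\perp}\int_{RU}\int_\cN\prod_j\big|\cV g_j\big(R\,\Gamma_j(y/R,\eta/R)+w_j\big)\big|\,\rmd\eta\,\rmd y\,\frac{\rmd w}{(1+|w|)^{2N+1}}.
\]
By \eqref{eq:curvedR} and Lemma~\ref{lem:mixed}(i), this is $\lesssim\prod_j\|g_j\|_{p_j}$. Now \eqref{eq:scaling} gives (i).\qed

\section{Applications}\label{sec:appl}

\subsection{Two functions}
For a bilinear form, it suffices to check lines. Give a vector $z_j=(u_j,\xi_j)$ the weight $\mu_j(z_j)=1/p_j$ if $u_j\neq0$, the weight $1/p_j'$ if $u_j=0\neq\xi_j$, and the weight $0$ if $z_j=0$.

\begin{proposition}
For $m=2$, inequality \eqref{eq:main} holds if and only if $\mu_1(z_1)+\mu_2(z_2)\geq1$ for every non-zero $z\in\cL$.
\end{proposition}
\begin{proof}
The condition says that $\delta(\bR z)\le0$ for all such $z$. Any $V\subseteq\cL$ carries the two flags $V\cap\{z_j=0\}\subseteq V\cap\{u_j=0\}\subseteq V$, $j=1,2$. Two flags have a common adapted basis. The number of basis vectors with $u_j\neq0$ is $a_j(V)$, and the number with $u_j=0\neq\xi_j$ is $b_j(V)$. So $\delta(V)$ is the sum of the excesses of the basis lines, and Theorem~\ref{thm:main} applies.
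\end{proof}

\subsection{Functions of one variable}
Let $A=0$ and $B_jx=v_j\cdot x$, where the non-zero vectors $v_j$ span $\bR^n$. For disjoint sets $E,F\subseteq\{1,\dots,m\}$ and $d\in\bR^E$, let $X(E,F,d)$ be the space of solutions $(x,\zeta)\in\bR^n\times\bR^F$ of
\begin{equation}\label{eq:system}
v_j\cdot x=0\quad(j\notin E),\qquad Qx+\sum_{j\in E}d_j(v_j\cdot x)v_j+\sum_{j\in F}\zeta_jv_j=0.
\end{equation}

\begin{proposition}\label{prop:scalar}
In this setting,
\[
\gamma=\max_{E,F,d}\Big(\dim X(E,F,d)-\sum_{j\in E}\frac1{p_j}-\sum_{j\in F}\frac1{p_j'}\Big).
\]
If moreover $n\le m\le2n$, any $n$ of the $v_j$ are linearly independent, and all $p_j=2$, then for $\Phi(x)=\frac12Qx\cdot x$ and $\chi\not\equiv0$,
\[
\|I_\lambda\|\approx\lambda^{-\frac{2n-m}4+\frac\gamma2}.
\]
\end{proposition}
\begin{proof}
An isotropic subspace of $\bR^2$ is a line $\xi=d_ju$, the line $u=0$, or $\{0\}$. Assign these to the indices in $E$, in $F$ and outside $E\cup F$, respectively. The intersection of their direct sum with $\cL$ is isomorphic to $X(E,F,d)$. By \eqref{eq:excess}, its excess is at least the quantity being maximised. Conversely, a subspace $V$ with isotropic projections determines a triple $(E,F,d)$ for which this quantity is at least $\delta(V)$. Lemma~\ref{lem:iso} now gives the formula.

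Under the additional hypotheses, a subspace $W\subseteq\cN$ of dimension $k\geq1$ has at least $n+k$ coordinates that do not vanish on it. Also $k\le m-n\le n$. Hence $\delta(\{0\}\times W)\le k-(n+k)/2\le0$, and Theorem~\ref{thm:decay} applies with $\sigma=(2n-m)/4$.
\end{proof}

For quadratic phases, this is the optimal exponent in the $L^2$ decay estimate of \cite{CLTT} recalled in the introduction.

\subsection{Cyclic phases}
Let $m\geq3$, read the indices modulo $m$, and consider
\begin{equation}\label{eq:cycle}
\Big|\int_{\bR^m}e^{2\pi i\sum_jx_jx_{j+1}}\prod_{j=1}^mf_j(x_j)\,\rmd x\Big|\lesssim\prod_{j=1}^m\|f_j\|_{p_j}.
\end{equation}
Call a set $E$ of indices \emph{independent} if it contains no two consecutive ones, and let $\partial E=\{j\pm1:j\in E\}$.

\begin{proposition}\label{prop:cycle}
Inequality \eqref{eq:cycle} holds if and only if
\[
\sum_{j=1}^m\frac1{p_j}\geq2\qquad\text{and}\qquad\sum_{j\in E}\frac1{p_j'}\le\sum_{j\in\partial E}\frac1{p_j'}\quad\text{for every independent set }E.
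\]
For equal exponents $p\in[1,2]$, it therefore holds exactly when $m\geq4$, or $m=3$ and $p\le3/2$.
\end{proposition}
\begin{proof}
In \eqref{eq:system}, the vector $\zeta$ is determined by $x$. We may thus identify $X=X(E,F,d)$ with the space of vectors $x$ supported in $E$ that satisfy
\[
x_{j-1}+d_jx_j+x_{j+1}=0\quad(j\in E),\qquad x_{j-1}+x_{j+1}=0\quad(j\notin E\cup F).
\]
By Theorem~\ref{thm:main} and Proposition~\ref{prop:scalar}, inequality \eqref{eq:cycle} is equivalent to
\begin{equation}\label{eq:cyclecond}
\dim X\le\sum_{j\in E}\frac1{p_j}+\sum_{j\in F}\frac1{p_j'}\qquad\text{for all }E,F,d.
\end{equation}

\noindent
\textbf{Step 1 (necessity).}
If $E$ is independent, $F=\partial E$ and $d=0$, then $\dim X=|E|$, and \eqref{eq:cyclecond} is the second condition. The first condition is automatic for $m\geq4$. For $m=3$ it follows by taking $E=\{1,2,3\}$ and $d_j=1$, for which $\dim X=2$.

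\medskip\noindent
\textbf{Step 2 (sufficiency).}
Fix $X$. If a coordinate $x_j$ with $j\in E$ vanishes on $X$, we remove $j$ from $E$. The vectors of $X$ still satisfy the equations, and the right-hand side of \eqref{eq:cyclecond} decreases. So we may assume that no such coordinate exists. If $E$ contains all indices, the recurrence gives $\dim X\le2$, and the first condition applies.

Otherwise, call $j,k\in E$ equivalent if $x_j$ and $x_k$ are proportional on $X$. Then $\dim X$ is at most the number of classes. On a maximal run of consecutive indices in $E$, the recurrence makes every coordinate a multiple of the first one. Hence consecutive elements of $E$ are equivalent.

Suppose that $\{j\}$ is a class. Then $j\pm1\notin E$. If $j\pm1\notin F$, the equation $x_j+x_{j\pm2}=0$ would put $j\pm2$ in the same class, so in fact $j\pm1\in F$. The one-element classes therefore form an independent set $E_1$ with $\partial E_1\subseteq F$. By the second condition and $1/p_j\geq1/2$,
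\[
\dim X\le|E_1|+\frac12|E\setminus E_1|\le\sum_{j\in E}\frac1{p_j}+\sum_{j\in E_1}\frac1{p_j'}\le\sum_{j\in E}\frac1{p_j}+\sum_{j\in F}\frac1{p_j'}.
\]
The last assertion follows from $|\partial E|\geq|E|$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:trunc}}\label{app}
Let $V\subseteq H$ be a subspace that maximises $\Delta$. We integrate first along $V$ and then over $V^\perp$.

\medskip\noindent
\textbf{Integration along $V$.}
The restrictions of the maps to $V$ satisfy the hypotheses of Theorem~\ref{thm:BCCT}(i), the second one by the maximality of $\Delta(V)$. After a dilation, that theorem gives
\[
\int_{\{v\in V:\,|\ell_0v|\le2R\}}\prod_iG_i(\ell_iv)\,\rmd v\lesssim R^{\Delta(V)}\prod_i\|G_i\|_{L^{r_i}(\ell_iV)}
\]
for all non-negative $G_i$. For $v'\in V^\perp$, the set $\{v\in V:|\ell_0(v+v')|\le R\}$ is contained in a translate of the above domain. Let $P_i$ be the orthogonal projection of $\bR^{d_i}$ onto $(\ell_iV)^\perp$, and put
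\[
\widetilde F_i(y)=\|F_i(w_i+y+\cdot)\|_{L^{r_i}(\ell_iV)},\qquad y\in(\ell_iV)^\perp.
\]
The integral in the lemma is then bounded by a constant times
\[
R^{\Delta(V)}\int_{V^\perp}\prod_i\widetilde F_i(P_i\ell_iv')\,\rmd v'.
\]

\medskip\noindent
\textbf{Integration over $V^\perp$.}
For $W\subseteq V^\perp$ we have $\dim P_i\ell_iW=\dim\ell_i(V+W)-\dim\ell_iV$. Therefore
\[
\dim W-\sum_i\frac{\dim P_i\ell_iW}{r_i}=\Delta(V+W)-\Delta(V)\le0.
\]
By Theorem~\ref{thm:BCCT}(ii), the last integral is controlled by the product of the $\ell^{r_i}(L^\infty)$ norms of the functions $\widetilde F_i$ on the spaces $P_i\ell_i(V^\perp)$.

If $r_i=\infty$, this norm is at most $\|F_i\|_\infty$. If $r_i<\infty$, then since $F_i$ is a step function,
\[
\widetilde F_i(y)^{r_i}\lesssim\sum_{\substack{\kappa\in\mathbb Z^{d_i}\\|P_i(\kappa-w_i)-y|\le\sqrt{d_i}}}F_i(\kappa)^{r_i}.
\]
When $y$ runs through the cubes of a unit lattice, each $\kappa$ occurs for a bounded number of cubes. Hence $\|\widetilde F_i\|_{\ell^{r_i}(L^\infty)}\lesssim\|F_i\|_{r_i}$, uniformly in $w_i$, and the lemma follows.\qed

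\end{document}
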